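\documentclass[11pt,a4paper,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\PP{\mathrm{P}}
\newcommand\EE{\mathrm{E}}
\newcommand\bP{\mathbb{P}}
\newcommand\bE{\mathbb{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\cA{\mathcal{A}}
\newcommand\cV{\mathcal{V}}
\newcommand\cM{\mathcal{M}}
\newcommand\cl{\mathsf{C}}
\newcommand\one{\mathbf{1}}
\DeclareMathOperator\Var{Var}

\begin{document}

\title{Mixing and diffusion for a ball of arbitrary mass in an ideal gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
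\maketitle

\begin{abstract}
We study the Rayleigh gas: a hard ball colliding elastically with an infinite ideal gas in equilibrium in $\RR^d$. The mass of the ball and the density of the gas are fixed and arbitrary, and the ball is not confined. For $d\geqslant3$ we prove that the system seen from the ball is mixing, with a rate for the process of collisions. For $d\geqslant13$ we deduce that the position of the ball converges to a non-degenerate Brownian motion. The proof combines a random Markov property, valid when no atom meets both the past and the future of the ball, with the dispersal of a Gaussian cloud of atoms in vacuum.
\end{abstract}

\section{Introduction}\label{s:intro}

A ball immersed in an ideal gas is the basic mechanical model of Brownian motion. The evolution is deterministic, and randomness enters only through the initial condition. One would like to know that the ball forgets its past and that it diffuses; see \cite{ST87} for a survey of the open problems of this theory. The obstacle is that the ball can meet the same atom several times. Its velocity is therefore not Markovian, and it might conceivably keep a group of atoms around itself for a very long time.

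The model is solvable when $d=1$ and the ball has the mass of an atom, and the Brownian limit in that case is due to Harris and Spitzer \cite{Harris,Spitzer}. For other masses in $d=1$, diffusive upper and lower bounds were obtained in \cite{SS86,ST86}.

In higher dimensions, most results concern limits in which repeated collisions disappear. These include the limit of large mass and high density \cite{DGL}, which follows \cite{Holley}, the Boltzmann--Grad limit on diverging time scales \cite{MS24}, and the mean-field limit for smooth potentials \cite{BLB}. We refer to \cite{BGSR,LT} for low-density results on related models. Another line of work keeps the parameters fixed and constrains the motion. Ergodicity holds when the body is confined by barriers which the atoms can cross \cite{GLR,ET90}, and a central limit theorem holds for a rod sliding along a line, in a gas whose atoms cross its path in bounded time \cite{BS95}.

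In this paper we treat the free ball, with no limit in the parameters and no restriction on them. The ball may be heavier than the atoms, lighter, or of the same mass. We settle the question of ergodicity and mixing in all dimensions $d\geqslant3$, and that of the Brownian limit for $d\geqslant13$. We do not obtain the Brownian limit for $3\leqslant d\leqslant12$.

Our starting point is the \emph{Random Markov Property} of Allasia, Baldasso, Blondel and Teixeira \cite{ABBT}, introduced for random walks in dynamic random environments. From the environment and some extra randomness, they build an indicator $\eta$ such that past and future decouple when $\eta=1$. In their Boolean example, $\eta=1$ means that no object of a Poisson process meets both the past cone and the future cone. An ideal gas is a Poisson process of lines in space-time. Infinitely many of these lines meet both cones, but for $d\geqslant3$ only finitely many meet both the past and the future of the ball itself. This leads to a Random Markov Property for the Rayleigh gas (Proposition~\ref{p:rmp}).

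It remains to get rid of those finitely many atoms. In \cite{ABBT}, uniform ellipticity steers the walk to a point where $\eta=1$, and we have no such control on the ball. The atoms around the ball would fly apart if no new atom arrived, but a long vacuum is exponentially unlikely. We show that a function which is close both to a function of the past and to a function of the future can be carried along a vacuum of duration $t$ through states which only contain a vacuum of polylogarithmic duration. Such a function is then almost constant (Proposition~\ref{p:main}), and mixing follows.

The rest of this section defines the model and states Theorem~\ref{t:main}. Section~\ref{s:construction} constructs the dynamics and collects geometric estimates. The Random Markov Property is proved in Section~\ref{s:decomposition}, and the dispersal argument occupies Section~\ref{s:dispersal}. Section~\ref{s:proof} concludes the proof, and Section~\ref{s:open} lists some questions.

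\subsection{Notation}

We write $|\cdot|$ for the Euclidean norm. A configuration of points $\xi$ is identified with its counting measure, and $\xi|_B$ is its restriction to $B$. The constants $c,C>0$ may change from line to line. They depend on the parameters $d,M,\rho$ below, and on an exponent $b$ fixed in Section~\ref{s:dispersal}.

\subsection{The Rayleigh gas}

Fix $d\geqslant3$. We choose units in which the radius of the ball, the mass of an atom and the temperature are all $1$. The remaining parameters are the mass $M>0$ of the ball and the density $\rho>0$ of the gas. Let $\varphi$ be the standard Gaussian density on $\RR^d$, let $\gamma=\mathcal N(0,M^{-1}\mathrm{Id})$, and set
\[
\mu(dx\,dv)=\rho\,\varphi(v)\,dx\,dv .
\]
A \emph{state} is a pair $\omega=(V,\xi)$. Here $V$ is the velocity of the ball, and $\xi$ lists the positions $x$ of the atoms relative to its center, together with their velocities $v$. Under the equilibrium law $\PP$, $V$ has law $\gamma$ and $\xi$ is an independent Poisson process of intensity $\mu$ on $\{|x|>1\}$.

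Atoms do not interact with each other, and everything moves freely between collisions. When an atom reaches a relative position $n$ with $|n|=1$ and $g=(V-v)\cdot n>0$, the velocities become
\begin{equation}\label{e:collision}
v'=v+Jn,\qquad V'=V-\frac JM\,n,\qquad\text{where } J=\frac{2Mg}{M+1}.
\end{equation}
We denote by $\theta_t\omega$ the state at time $t\in\RR$, by $V(t)$ the velocity of the ball, and by $Q(t)=\int_0^tV(s)\,ds$ its position.

\subsection{Tubes and histories}

We identify $(x,v)$ with the line $s\mapsto x+sv$. For an interval $I$, the lines meeting the tube swept by the ball during $I$ form the set
\[
S(I)=\big\{(x,v):\ |x+sv-Q(s)|\leqslant1\text{ for some }s\in I\big\}.
\]
We write $S^+=S([0,\infty))$ and $S^-=S((-\infty,0])$. These two sets play the role of the cones of \cite{ABBT}. If $0\in I$, the atoms of $\xi$ in $S(I)$ are exactly those which collide during $I$.

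\begin{definition}
The \emph{history} $\cH(I)$ is the $\sigma$-algebra generated by the velocity of the ball during $I$, and by the relative positions and velocities during $I$ of the atoms which collide during $I$. We set
\[
\alpha(t)=\sup\big\{|\PP(B\cap B')-\PP(B)\PP(B')|:\ B\in\cH((-\infty,0]),\ B'\in\cH([t,\infty))\big\}.
\]
\end{definition}

When $0\in I$, the history $\cH(I)$ is generated by $V$ and $\xi|_{S(I)}$. In particular, $\cH(I\cup I')=\cH(I)\vee\cH(I')$ if both intervals contain $0$. We call $(V,\xi|_{S^-})$ the \emph{past} of a state and $(V,\xi|_{S^+})$ its \emph{future}.

\subsection{Main results}

\begin{theorem}\label{t:main}
Let $d\geqslant3$, $M>0$ and $\rho>0$.
\begin{enumerate}
\item Mixing. The flow $(\theta_t)$ is mixing under $\PP$. Moreover, for $t\geqslant2$,
\[
\alpha(t)\leqslant C\exp\big(-c(\log t)^{2/3}\big)\quad\text{if }d=3,\qquad\qquad \alpha(t)\leqslant Ct^{-c}\quad\text{if }d\geqslant4 .
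\]
If $d\geqslant7$, then $\alpha(t)=O(t^{-\kappa})$ for every
\[
\kappa<\kappa_d:=\frac{4(d-1)(d-2)}{d^2+29d-24}.
\]
\item Law of large numbers. As $t\to\infty$, $Q(t)/t\to0$ $\PP$-almost surely, while $\liminf\EE|Q(t)|^2/t>0$.
\item Invariance principle. If $d\geqslant13$, there is $\sigma\in(0,\infty)$ such that $\EE|Q(t)|^2/t\to d\sigma^2$, and $(Q(nt)/\sqrt n)_{t\geqslant0}$ converges in $\PP$-distribution, locally uniformly, to $\sigma$ times a standard Brownian motion in $\RR^d$.
\end{enumerate}
\end{theorem}

\begin{remark}
The first item implies return to equilibrium. If the initial law is absolutely continuous with respect to $\PP$, then the probability that $\theta_t\omega\in B$ tends to $\PP(B)$, for every measurable $B$.
\end{remark}

\paragraph{Relations to previous work}

The closest result is that of Erd\H os and Tuyen \cite{ET90}, who prove convergence to equilibrium and the Bernoulli property for a ball confined by a barrier. We know of no published proof of ergodicity, or of a central limit theorem, for the free ball with fixed parameters in dimension $d\geqslant2$.

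Several ideas in the proof come from elsewhere. The indicator $\eta$ and the use of resampling are adapted from \cite{ABBT}. Splitting a Poisson field of trajectories according to whether they meet the past of a walker is the basis of the work of Bethuelsen and V\"ollering \cite{BV} on random walks on random walks in high dimensions. Lemma~\ref{l:stopping} is an instance of the standard theory of stopping sets. The monotonicity used in Lemma~\ref{l:domination} is the one used by Illner and Pulvirenti \cite{IP} for a rare gas expanding in vacuum. Finally, Proposition~\ref{p:main} is exploited as a weak Poincar\'e inequality in the sense of \cite{RW}. The new step is the argument of Section~\ref{s:dispersal}, which transfers dispersal in vacuum to the gas at full density.

\section{Formal construction}\label{s:construction}

Call a motion \emph{regular} if each bounded time interval contains finitely many contacts, and each contact involves a single atom and has $g>0$. A regular motion is determined by its initial state. With finitely many atoms, in $\RR^d$ or on a torus, the system is a billiard. We use the classical facts that Lebesgue-almost every initial condition then has a regular motion for all times, and that the flow preserves Lebesgue measure (see \cite[Chapter 6]{CFS} and \cite[Chapter 4]{CIP}). The extension to the infinite gas is also known, see \cite{DGL}, and we recall the argument.

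\begin{lemma}
$\PP$-almost every state has a regular motion, and $\theta_t$ preserves $\PP$.
\end{lemma}

\begin{proof}
Fix $t>0$ and $a>1$. Restrict $\xi$ to the centered cube of side $n$, and run the dynamics on the corresponding torus. The law of this system, seen from the ball, is invariant, because its density depends only on the energy and the number of atoms. Hence, with probability at least $1-Ct/K$, the ball stays within distance $K$ of the origin during $[-t,t]$.

The lines which come within distance $K+a$ of the origin during $[-t,t]$ have finite $\mu$-measure. With probability tending to $1$ as $n\to\infty$, the configuration $\xi$ and its periodization have the same finite family of atoms on these lines, and the energy of this family and of the ball is too small for any of them to travel a distance $n/4$. On these events the motion on the torus provides a regular motion of $\omega$ during $[-t,t]$, and the two agree within distance $a$ of the ball. Let $n\to\infty$ and then $K\to\infty$.
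\end{proof}

The law $\PP$ is also invariant under rotations, and under the reversal of all velocities, which exchanges past and future. We measure the speed of the ball by
\[
W^\pm=1+\sup_{s\geqslant1}\frac1s\int_0^s|V(\pm a)|\,da .
\]
Jensen's inequality and the maximal ergodic theorem, applied to $e^{M|V|^2/4}$, give
\begin{equation}\label{e:speed}
\PP(W^\pm\geqslant1+u)\leqslant2^{d/2}e^{-Mu^2/4},\qquad u\geqslant0 .
\end{equation}
The next lemma does not involve the dynamics.

\begin{lemma}\label{l:geometry}
The following bounds hold for any locally Lipschitz path $Q$ with derivative $V$.
\begin{enumerate}
\item For fixed $v$, the set of $x$ such that $(x,v)\in S([a,a'])\setminus S(\{a\})$ has volume at most $C\int_a^{a'}(|V(s)|+|v|)\,ds$. The same holds with $S(\{a'\})$ in place of $S(\{a\})$.
\item For $a,a'\geqslant0$, $\ \mu\big(S((-\infty,-a'])\cap S([a,\infty))\big)\leqslant CW^-W^+(1+a+a')^{2-d}$.
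\item $\mu(S^-\cap S^+)\leqslant C\max(W^-,W^+)^{3/2}$.
\item For $t,R\geqslant1$ and $z\in\RR^d$, $\ \int_{S^+}e^{-|x-tv-z|^2/2R^2}\,d\mu\leqslant CW^+R^d\,t^{1-d}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first item bounds the volume swept by a unit ball moving along $s\mapsto Q(s)-sv$ in terms of the length of that curve.

For $k\geqslant0$, cut the path during $[k,k+1]$ into $n_k^+$ pieces of length at most $1$, in such a way that $\sum_{k<m}n^+_k\leqslant mW^+$ for all $m$. A line meeting the tube of one piece is, at time $k+1$, within distance $2+|v|$ of a fixed point of that piece. Define $n_k^-$ in the same way for $[-k-1,-k]$, with reference time $-k-1$.

The map $(x,v)\mapsto(x+sv,x+s'v)$ has Jacobian $|s-s'|^d$. Splitting according to $\lfloor|v|\rfloor=j$, we find for any points $z,z'$ that
\[
\mu\big(|x+sv-z|\leqslant2+|v|,\ |x+s'v-z'|\leqslant2+|v|\big)\leqslant C\sum_{j\geqslant0}\frac{e^{-j^2/2}(3+j)^{2d}}{|s-s'|^{d}}\leqslant\frac C{|s-s'|^{d}} .
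\]
The measure in the second item is thus at most $C\sum n_k^+n_{k'}^-(k+k'+2)^{-d}$, where $k\geqslant\lfloor a\rfloor$ and $k'\geqslant\lfloor a'\rfloor$. The terms with $2^i\leqslant k+k'+2<2^{i+1}$ contribute at most $CW^-W^+2^{i(2-d)}$, and we sum over $i$.

For the third item, let $w=\max(W^-,W^+)$ and split the future at time $\sqrt w$. The first two items give the bound $Cw\sqrt w+Cw^2/\sqrt w$.

For the last item, use the same change of variables with times $-t$ and $k+1$. Each piece contributes at most $CR^d(t+k+1)^{-d}$, and we sum dyadically again.
\end{proof}

\section{Independent decomposition}\label{s:decomposition}

We will often condition on part of the gas. We therefore consider states of the form
\begin{equation}\label{e:setting}
(V,\chi+\zeta),\qquad (V,\chi)\text{ fixed},\qquad \zeta\text{ Poisson of intensity }\nu .
\end{equation}
We assume that the motion is almost surely regular, and that $\nu$ is bounded by $\mu$ or by a translate of $\mu$ in the velocity variable. In all applications, \eqref{e:setting} is obtained by conditioning a law which is absolutely continuous with respect to $\PP$, or to a Galilean transform of $\PP$, so regularity is automatic.

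We use the Mecke formula \cite[Theorems 4.1 and 4.4]{LP}: for $f\geqslant0$,
\[
\EE\sum_{\beta\subset\zeta,\ \#\beta=k}f(\beta,\zeta-\beta)=\frac1{k!}\int\EE f(\beta,\zeta)\,\nu^{\otimes k}(d\beta).
\]
It will be combined with the following observation.
\begin{equation}\label{e:stopping}
\begin{gathered}
\text{If $0\in I$, adding or removing atoms outside $S(I)$}\\
\text{does not change the motion of the ball during $I$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{l:stopping}
Let $I$ be a compact interval containing $0$, or $I=[0,\varsigma]$ with $\varsigma$ a bounded stopping time of $Q$. For a finite configuration $\beta$, let $S_\beta$ be the set $S(I)$ computed in the state $(V,\chi+\beta)$.
\begin{enumerate}
\item The law of $\zeta|_{S(I)}$ is
\begin{equation}\label{e:law}
\sum_{k\geqslant0}\frac1{k!}\,\one_{\beta\subset S_\beta}\,e^{-\nu(S_\beta)}\,\nu^{\otimes k}(d\beta),
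\end{equation}
where the indicator includes regularity of the motion during $I$.
\item Given $\zeta|_{S(I)}$, the rest of $\zeta$ is a Poisson process of intensity $\nu$ outside $S(I)$. This also holds for unbounded intervals containing $0$.
\item For $\lambda\in\RR$, $\ \EE\exp\big(\lambda\zeta(S(I))-(e^\lambda-1)\nu(S(I))\big)\leqslant1$.
\item $\EE\,\zeta(B)=\EE\,\nu(B)$ whenever $B$ is a finite Boolean combination of deterministic sets and of sets $S(I')$, with $I'$ deterministic intervals containing $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:stopping}, a finite $\beta\subset\zeta$ equals $\zeta|_{S(I)}$ if and only if $\beta\subset S_\beta$ and $\zeta-\beta$ has no point in $S_\beta$. Summing over $\beta$ with the Mecke formula proves the first two items for bounded intervals. Unbounded intervals follow by martingale convergence of the conditional Laplace functionals.

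The expectation in the third item is the total mass of \eqref{e:law} with $\nu$ replaced by $e^\lambda\nu$. This is the expected number of subsets $\beta$ with the above two properties in a Poisson process of intensity $e^\lambda\nu$. There is at most one such subset, because regular motions are unique.

Finally, \eqref{e:stopping} shows that whether a line belongs to $S(I')$ does not depend on the presence of an atom on that line. The last item is then the Mecke formula with $k=1$.
\end{proof}

We can now define $\eta$. Let $\zeta'$ be an independent copy of $\zeta$. With $S^\pm$ computed in the state $(V,\chi+\zeta)$, set
\[
\eta=\one\big\{\text{no atom of $\zeta+\zeta'$ lies in }S^-\cap S^+\big\},\qquad \zeta^*=\zeta'|_{S^-}+\zeta|_{(S^-)^c}.
\]

\begin{proposition}[Random Markov Property]\label{p:rmp}
The configuration $\zeta^*$ has the law of $\zeta$ and is independent of the past of $(V,\chi+\zeta)$. When $\eta=1$, the states $(V,\chi+\zeta)$ and $(V,\chi+\zeta^*)$ have the same future. Moreover,
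\[
\PP(\eta=0)\leqslant2\,\EE\,\nu(S^-\cap S^+).
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{l:stopping}(2), given $\zeta|_{S^-}$, the two parts of $\zeta^*$ are independent Poisson processes on complementary sets. The configurations $\zeta$ and $\zeta^*$ differ only by atoms in $S^-$. When $\eta=1$, none of these lies in $S^+$, and \eqref{e:stopping} applies. The last bound follows from Lemma~\ref{l:stopping}(4) and the independence of $\zeta'$.
\end{proof}

Back under $\PP$, a first consequence is that a long window of the history is almost a Markov state. Let $\Pi_L=\EE[\,\cdot\,|\,\cH([-L,L])]$.

\begin{corollary}\label{c:markov}
Let $L\geqslant1$. If $G$ is $\cH((-\infty,L])$-measurable, $F$ is $\cH([-L,\infty))$-measurable and $|F|,|G|\leqslant1$, then
\[
\big|\EE[GF]-\EE[G\,\Pi_LF]\big|\leqslant CL^{2-d}.
\]
\end{corollary}

\begin{proof}
Given $\cH([-L,L])$, we are in the setting \eqref{e:setting}, with $\nu$ the restriction of $\mu$ to the complement of $S([-L,L])$. Under this conditioning $G$ is a function of the past and $F$ is a function of the future. Their conditional covariance is therefore at most twice the conditional probability that $\eta=0$. By Lemma~\ref{l:geometry}(2), $\nu(S^-\cap S^+)\leqslant CW^-W^+L^{2-d}$, and we conclude with \eqref{e:speed}.
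\end{proof}

We also need to know how many atoms link the past to the future, and where they are.

\begin{lemma}\label{l:active}
Let $\xi'$ be an independent copy of $\xi$. For large $\ell$, with probability at least $1-C\ell^{2-d}$, the set $S^-\cap S^+$ contains at most $\sqrt\ell\log^2\ell$ atoms of $\xi+\xi'$, all of which satisfy $|x|\leqslant\ell\log\ell$.
\end{lemma}

\begin{proof}
Let $u=(\log\ell)^{2/3}$ and $B=S([0,\ell])$. By \eqref{e:speed} we may assume that $W^\pm\leqslant u$. By Lemmas~\ref{l:stopping}(4) and~\ref{l:geometry}, the expected number of atoms in $(S^-\cap S^+)\setminus B$ is at most $C\ell^{2-d}$, and the expected number of atoms in $B$ with $|v|>u$ is at most $C\ell e^{-u^2/4}$. We may assume that there are no such atoms. Every atom in $S^-\cap S^+$ then lies in $B$ and satisfies $|x|\leqslant1+2u\ell\leqslant\ell\log\ell$.

We count these atoms by applying Lemma~\ref{l:stopping}(3) twice: to $\xi$ with $\lambda=\ell^{-1/2}$, and, conditionally on the past, to $\xi|_{(S^-)^c}$ with $\lambda=-\ell^{-1/2}$. Outside an event of probability $2e^{-u^2}$, this gives
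\begin{align*}
\xi(B)&\leqslant\mu(B)+\ell^{-1/2}\mu(B)+u^2\sqrt\ell,\\
\xi(B\setminus S^-)&\geqslant\mu(B\setminus S^-)-\ell^{-1/2}\mu(B)-u^2\sqrt\ell .
\end{align*}
Since $\mu(B)\leqslant Cu\ell$ and $\mu(S^-\cap S^+)\leqslant Cu^2$, subtracting yields $\xi(B\cap S^-)\leqslant Cu^2\sqrt\ell$. Finally, given $\omega$, the variable $\xi'(S^-\cap S^+)$ is Poisson with mean at most $Cu^2$. It exceeds $\sqrt\ell$ with probability smaller than any power of $\ell$.
\end{proof}

\section{Dispersal}\label{s:dispersal}

Fix an exponent
\[
b>b_d:=\frac{5d-4}{2d-2}.
\]
This section proves that the past and the remote future have almost no function in common.

\begin{proposition}\label{p:main}
There is a constant $C$ such that the following holds for large $\ell$, with
\[
t=\lceil\ell^b\rceil,\qquad A=\ell^{d/4+2b}\exp\big(C(\log\ell)^{d/(2d-4)}\big).
\]
If $G$ is $\cH((-\infty,-t])$-measurable, $F$ is $\cH([t,\infty))$-measurable and $|F|,|G|\leqslant1$, then
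\[
\Var F+\Var G\leqslant A\,\EE\big[(F-G)^2\big]+C\ell^{2-d}.
\]
\end{proposition}

Throughout the section we fix such $F$ and $G$, and write $\delta^2=\EE[(F-G)^2]$. We also set
\[
U=\Big\lceil\sqrt{16d\log t/M}\,\Big\rceil,\qquad T=\big\lceil C_*U^{2/(d-2)}\big\rceil,\qquad h=U^{-2},\qquad \cM=h\ZZ\cap[-t,t].
\]
Here $U$ will bound the speed of the ball, $2T$ is the duration of a short vacuum, and $\cM$ is a mesh of times. The constant $C_*$ is chosen large, so that $U^2T^{2-d}$ is as small as needed in the proofs of Lemmas~\ref{l:median} and~\ref{l:transport}.

Let us describe the plan. We split the gas into a finite \emph{cloud} and a \emph{background}, and let the ball and the cloud evolve alone. At each time $s\in\cM$ we put the background back, except for the atoms which would touch the ball within time $T$. The Random Markov Property shows that $F$ is then essentially determined by the cloud, and its value barely changes from one mesh point to the next. At time $t$ the cloud has dispersed, so this value depends only on the velocity of the ball. A single collision removes that last dependence.

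\subsection{The cloud and the background}

In this section positions are taken in a fixed frame, in which the center of the ball is denoted by $X$. A configuration is turned into a state by translating the ball to the origin. For a width $R\geqslant1$, let
\[
p_s(x,v)=\exp\big(-|x-sv|^2/2R^2\big).
\]
Let $\mathbf M_s$ be the law of $(X,V,\chi)$, where $V\sim\gamma$, then $X\sim\mathcal N(sV,R^2M^{-1}\mathrm{Id})$, and then $\chi$ is a Poisson process of intensity $p_s\mu$ outside the ball centered at $X$. Note that $\chi$ is finite.

Under $\bP$, the cloud $\cl=(X,V,\chi)$ has law $\mathbf M_0$. We let it evolve with no other atoms present, and call this the \emph{vacuum motion}. We denote by $\bar V(s)$ the velocity of the ball in this motion, and by $\cV(I)$ the set of lines meeting its tube during $I$. The background $\zeta$ is an independent Poisson process of lines, of intensity $(1-p_0)\mu$. At time $s$ its intensity is $(1-p_s)\mu$. We write $\bP^\cl$ and $\bE^\cl$ for conditioning on the cloud.

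\begin{lemma}\label{l:domination}
For all $s\in\RR$ and $R\geqslant1$, the law of the vacuum motion at time $s$ is at most $C\,\mathbf M_s$.
\end{lemma}

\begin{proof}
Along the vacuum motion, consider
\[
\mathcal I(s)=M|X(s)-s\bar V(s)|^2+\sum_i|x_i(s)-sv_i(s)|^2 .
\]
This quantity is constant between collisions. A collision conserves the energy and, by \eqref{e:collision}, increases $MX\cdot\bar V+\sum_ix_i\cdot v_i$ by $J$. A collision at time $s$ therefore changes $\mathcal I$ by $-2sJ$. Hence $\mathcal I(s)\leqslant\mathcal I(0)$ for all $s\in\RR$.

On configurations with $k$ atoms, the Lebesgue density of $\mathbf M_s$ is
\[
c_{k,R}\,\exp\big(-\text{energy}-\mathcal I(s)/2R^2\big)\,\exp\Big(\int_{|x-X|\leqslant1}p_s\,d\mu\Big),
\]
where $c_{k,R}$ does not depend on $s$. The last factor lies between $1$ and $C$. The result follows, since the flow preserves the energy and Lebesgue measure.
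\end{proof}

Let $\hat\omega_s$ be the state formed at time $s$ by the cloud and by all the background atoms outside the ball. If the cloud had law $\mathbf M_s$ at that time, this state would have law $\PP$ and would be independent of $X-sV$. In particular,
\begin{equation}\label{e:hat}
\hat\omega_0\text{ has law }\PP\text{ and is independent of $X$,}\qquad \bP(\hat\omega_s\in\cdot\,)\leqslant C\,\PP .
\end{equation}
Let $\omega_s$ be obtained from $\hat\omega_s$ by deleting the background atoms in
\[
\cV_s=\cV([s-T,s+T]).
\]
Started from $\omega_s$, the ball follows the vacuum motion for a time $T$ in both directions. Given the cloud, $\omega_s$ is of the form \eqref{e:setting}.

\subsection{Good clouds}

\begin{definition}\label{d:good}
The cloud is \emph{good} if the following conditions hold.
\begin{enumerate}
\item[(a)] The average of $|\bar V|$ over each interval $[jh,(j+1)h]\subset[-2t,2t]$, $j\in\ZZ$, is at most $U$.
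\item[(b)] For every $s\in\cM$, $\ \bE^\cl[W^\pm(\omega_s)^2]\leqslant16U^2$.
\item[(c)] The vacuum motion has no collision in $[t,t+T]$, and the $\bP^\cl$-probability that an atom of the cloud collides in the future of $\omega_t$ is at most $1/100$. The same holds for $[-t-T,-t]$ and the past of $\omega_{-t}$.
\end{enumerate}
We denote this event by $\cA$, and the event in (a) by $\cA_0$.
\end{definition}

\begin{lemma}\label{l:good}
For large $t$ and all $R\geqslant1$, $\ \bP(\cA^c)\leqslant e^{CU^{3/2}}R^d\,t^{1-d}$.
\end{lemma}

\begin{proof}
We have $e^{-MU^2/8}\leqslant t^{-2d}$. By Lemma~\ref{l:domination}, the law of $\bar V(s)$ is at most $C\gamma$. Jensen's inequality and a union bound give $\bP(\cA_0^c)\leqslant CtU^2e^{-MU^2/4}\leqslant t^{-d}$. By time reversal, it is enough to treat the conditions on the future in (b) and (c).

Fix $s\in\cM$ and let $\tilde\omega=\theta_T\omega_s$. This is the state $\hat\omega_{s+T}$ with the background atoms in $\cV_s$ deleted. For $u\geqslant U$, consider the stopping time
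\[
\varsigma_u=\inf\Big\{a>0:\ \int_0^a|V(a')|\,da'\geqslant u\max(a,1)\Big\}.
\]
It satisfies $\{W^+>1+u\}\subset\{\varsigma_u<\infty\}\subset\{W^+\geqslant1+u\}$. Take $s+T$ as the origin of time. Consider the path which follows the vacuum motion during $[-2T,0]$, then the ball until $\varsigma_u$, and is constant otherwise. On $\cA_0$ it has $W^\pm\leqslant1+2u$, so Lemma~\ref{l:geometry}(3) gives
\[
\mu\big(\cV_s\cap S([0,\varsigma_u])\big)\leqslant Cu^{3/2}.
\]
Now compare the two laws \eqref{e:law}, with and without the lines of $\cV_s$. For any event $E$ determined by the cloud and by the background atoms met before time $\min(\varsigma_u,n)$, we get
\begin{equation}\label{e:compare}
\bP(\tilde\omega\in E,\ \cA_0)\leqslant e^{Cu^{3/2}}\,\bP(\hat\omega_{s+T}\in E).
\end{equation}
This extends to increasing unions of such events over $n$.

We first take $E=\{\varsigma_u<\infty\}$. By \eqref{e:hat} and \eqref{e:speed},
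\[
\bP\big(W^+(\tilde\omega)>1+u,\ \cA_0\big)\leqslant Ce^{Cu^{3/2}-Mu^2/4},\qquad u\geqslant U.
\]
Integrating, $\bE[W^+(\tilde\omega)^2;\ W^+(\tilde\omega)>1+U,\ \cA_0]\leqslant t^{-2d}$. So on $\cA_0$, outside an event of probability $t^{-2d}$, we have $\bE^\cl[W^+(\tilde\omega)^2]\leqslant(1+U)^2+1$. On $\cA_0$ we also have $W^+(\omega_s)\leqslant2U+W^+(\tilde\omega)$. A union bound over $\cM$ takes care of (b).

We turn to (c). If the vacuum motion has a collision in $[t,t+T]$, then at time $t$ some atom of the cloud is on a line meeting the straight tube of velocity $\bar V(t)$. By Lemmas~\ref{l:domination} and~\ref{l:geometry}(4), this has probability at most $CR^dt^{1-d}$.

Next, suppose that the cloud has law $\mathbf M_{s'}$ at time $s'=t+T$. Given the ball and the background, its atoms form a Poisson process of intensity at most $p_{s'}\mu$. By Lemmas~\ref{l:stopping}(4) and~\ref{l:geometry}(4), the expected number of them in $S^+(\hat\omega_{s'})$ is at most $CR^dt^{1-d}$. Lemma~\ref{l:domination} transfers this bound to $\bP$. Apply \eqref{e:compare} with $s=t$ and $u=U$, to the event that $\varsigma_U<\infty$ or an atom of the cloud collides before $\varsigma_U$. This gives
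\[
\bP\big(\text{an atom of the cloud collides in the future of }\tilde\omega,\ \cA_0\big)\leqslant Ce^{CU^{3/2}}\big(t^{-2d}+R^dt^{1-d}\big).
\]
Markov's inequality concludes the proof.
\end{proof}

\subsection{Transporting the median}

For $s\in\cM$, let
\[
Y_s=F(\theta_{-s}\omega_s),\qquad Z_s=G(\theta_{-s}\omega_s),\qquad \delta_s^2=\bE^\cl\big[(Y_s-Z_s)^2\big],\qquad \Delta=\sum_{s\in\cM}\delta_s .
\]
Since $|s|\leqslant t$, the variable $Y_s$ is a function of the future of $\omega_s$, and $Z_s$ is a function of its past. Let $m_s$ be the smallest median of $Y_s$ under $\bP^\cl$.

Given the cloud, $\omega_s$ has the law of $\hat\omega_s$ conditioned on having no background atom in $\cV_s$. On $\cA_0$, Lemma~\ref{l:geometry}(1) gives $\mu(\cV_s)\leqslant CUT$. By \eqref{e:hat} and the invariance of $\PP$, we get $\bE[\delta_s^2;\cA_0]\leqslant Ce^{CUT}\delta^2$. Since $\#\cM\leqslant3tU^2$,
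\begin{equation}\label{e:Delta}
\bE[\Delta^2;\cA]\leqslant e^{CUT}\,t^2\delta^2 .
\end{equation}

\begin{lemma}\label{l:median}
For a good cloud and $s\in\cM$,
\[
\bP^\cl\big(|Y_s-m_s|\leqslant20\delta_s\big)\geqslant0.98,\qquad \bP^\cl\big(|Z_s-m_s|\leqslant30\delta_s\big)\geqslant0.97 .
\]
\end{lemma}

\begin{proof}
Apply Proposition~\ref{p:rmp} to $\omega_s$ under $\bP^\cl$. The intensity $\nu$ of the background vanishes on $S([-T,T])$. By Lemma~\ref{l:geometry}(2) and condition (b),
\[
\bP^\cl(\eta=0)\leqslant CU^2T^{2-d}\leqslant0.01 .
\]
There is thus a copy $Y^*$ of $Y_s$ which is independent of $Z_s$ and equals $Y_s$ with probability at least $0.99$. By Chebyshev's inequality, $|Y_s-Z_s|\leqslant10\delta_s$ with probability at least $0.99$. Hence $|Y^*-Z_s|\leqslant10\delta_s$ with probability at least $0.98$.

By independence, some fixed interval of length $20\delta_s$ contains $Y_s$ with probability at least $0.98$. This interval contains $m_s$, and both bounds follow.
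\end{proof}

For $V\in\RR^d$, let $\mathbf R^+_V$ be the law of the following state. The ball has velocity $V$, and the gas is a Poisson process of intensity $\mu$ on the lines which miss the straight tube of velocity $V$ during $[0,T]$. Let $\Gamma^+(V)$ be the smallest median of $F\circ\theta_{-t}$ under $\mathbf R_V^+$. Define $\Gamma^-(V)$ in the same way, using $[-T,0]$ and $G\circ\theta_t$. These two functions take values in $[-1,1]$ and do not depend on $R$.

\begin{lemma}\label{l:transport}
Assume that $UR^dt^{1-d}$ is smaller than a suitable constant. For a good cloud,
\[
\big|m_0-\Gamma^+(\bar V(t))\big|+\big|m_0-\Gamma^-(\bar V(-t))\big|\leqslant C\Delta .
\]
\end{lemma}

\begin{proof}
Let $s$ and $s+h$ be in $\cM$. By Lemma~\ref{l:geometry}(1) and condition (a), the symmetric difference of $\cV_s$ and $\cV_{s+h}$ has measure at most $CUh\leqslant0.01$. If it contains no background atom, then $\omega_{s+h}=\theta_h\omega_s$, and so $Y_{s+h}=Y_s$. With positive probability this happens together with the events of Lemma~\ref{l:median} for $Y_s$ and $Y_{s+h}$. Therefore
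\[
|m_{s+h}-m_s|\leqslant20(\delta_s+\delta_{s+h}),
\]
and $|m_0-m_{\pm t}|\leqslant40\Delta$.

We now compare $\omega_t$ with $\mathbf R^+_{\bar V(t)}$. By condition (c), the vacuum tube is straight during $[t,t+T]$. We obtain a state of law $\mathbf R^+_{\bar V(t)}$ from $\omega_t$ by removing the atoms of the cloud and adding an independent Poisson process. The intensity of that process vanishes on $\cV([t,t+T])$ and is at most $p_t\mu+\one_{\cV([t-T,t])}\,\mu$. By items (4) and (2) of Lemma~\ref{l:geometry}, and conditions (a) and (b), the expected number of added atoms in $S^+(\omega_t)$ is at most
\[
CUR^dt^{1-d}+CU^2T^{2-d}\leqslant0.02 .
\]
By condition (c) and \eqref{e:stopping}, the two states have the same future with probability at least $0.97$. Under $\mathbf R^+_{\bar V(t)}$, the variable $F\circ\theta_{-t}$ is thus within $20\delta_t$ of $m_t$ with probability at least $0.95$. This gives $|m_t-\Gamma^+(\bar V(t))|\leqslant20\delta_t$.

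The same argument for the past of $\omega_{-t}$, with $Z_{-t}$ in place of $Y_t$, gives $|m_{-t}-\Gamma^-(\bar V(-t))|\leqslant30\delta_{-t}$.
\end{proof}

\subsection{Forgetting the velocity}

We first use a cloud of width $R=1$ to show that $\Gamma^+$ is almost constant.

\begin{lemma}\label{l:velocity}
Let $\bar m=\int\Gamma^+d\gamma$. Then
\[
\int(\Gamma^+-\bar m)^2\,d\gamma\leqslant e^{CUT}t^2\delta^2+e^{CU^{3/2}}t^{1-d}.
\]
\end{lemma}

\begin{proof}
Take $R=1$. By Lemmas~\ref{l:good} and~\ref{l:transport} and by \eqref{e:Delta}, the quantity
\[
\varepsilon=\bE\big[(\Gamma^+(\bar V(t))-\Gamma^-(\bar V(-t)))^2\big]
\]
satisfies the announced bound. Given $(X,V)$, the cloud has no atom with probability at least $c$. Hence $\int(\Gamma^+-\Gamma^-)^2d\gamma\leqslant C\varepsilon$.

Next consider clouds with $|X|\leqslant1$ and a single atom, which collides with normal $n$ at a time $a\in[0,1/(1+|v-V|)]$. The initial position of this atom is $x=X+n+a(V-v)$, so $|x|\leqslant3$ and $dx=g\,da\,dn$. There is no other collision, so $\bar V(-t)=V$ and $\bar V(t)=V'$. Restricting $\varepsilon$ to these clouds, and replacing $\Gamma^-$ by $\Gamma^+$, we obtain
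\begin{equation}\label{e:dirichlet}
\int\big(\Gamma^+(V')-\Gamma^+(V)\big)^2\,\frac{g_+}{1+|v-V|}\,\varphi(v)\,dv\,dn\,\gamma(dV)\leqslant C\varepsilon .
\end{equation}

Up to a constant, the left side is the Dirichlet form of the following Markov kernel $K$. Sample $v$ with density $\varphi$ and $n$ uniformly on the sphere. Jump from $V$ to $V'$ with probability $g_+/(1+|v-V|)$, and stay at $V$ otherwise. The map $(V,v,n)\mapsto(V',v',-n)$ is an involution which preserves Lebesgue measure, the energy, $g$ and $|v-V|$. Hence $K$ is reversible with respect to $\gamma$.

Since $V'\cdot n=((M-1)V\cdot n+2v\cdot n)/(M+1)$ and $|M-1|<M+1$, we have
\[
|V'|^2-|V|^2\leqslant-c(V\cdot n)^2+C|v|^2 .
\]
The jump has probability at least $1/3$ when $|V|\geqslant10$, $|v|\leqslant1$ and $V\cdot n\geqslant|V|/2$. Therefore
\[
\int|V'|^2K(V,dV')\leqslant(1-c)|V|^2+C .
\]
Moreover, $V'-V=-2gn/(M+1)$. In polar coordinates, $K(V,\cdot)$ thus dominates a density which is at least $c\,|V'-V|^{2-d}$ when $V$ and $V'$ stay in a bounded set. By Harris' theorem \cite[Chapter 15]{MT}, these drift and minorization conditions make $K$ geometrically ergodic. A reversible geometrically ergodic kernel has a spectral gap in $L^2$ \cite{RR}. The variance of $\Gamma^+$ is therefore at most a constant times the left side of \eqref{e:dirichlet}.
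\end{proof}

\subsection{Proof of Proposition~\ref{p:main}}

We now use a cloud wide enough to contain all the atoms of Lemma~\ref{l:active}. Let
\[
R=\ell^{5/4}\log^3\ell,\qquad \hat\bP=\bP\big(\,\cdot\,\big|\,|X|\leqslant\ell\big)\leqslant C(R/\ell)^d\,\bP .
\]
The assumption of Lemma~\ref{l:transport} holds for large $\ell$. By \eqref{e:hat}, the state $\omega=\hat\omega_0$ has law $\PP$ under $\hat\bP$. Apply Proposition~\ref{p:rmp} to $\omega$, conditionally on the cloud. This provides an indicator $\eta$ and a resampled state $\omega^*$, with $F(\omega)=F(\omega^*)$ when $\eta=1$.

We first show that $\eta=1$ is likely given the past. The cloud, the background and its independent copy can be constructed from $X$, $\omega$ and an independent copy $\xi'$ of the whole gas. To do so, mark each atom of $\xi+\xi'$ as background independently, with probability
\[
1-e^{-|X+x|^2/2R^2}\leqslant|X+x|^2/2R^2,
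\]
where $x$ is its position relative to the ball. On the event of Lemma~\ref{l:active}, and if $|X|\leqslant\ell$, the probability that an atom in $S^-\cap S^+$ is marked is at most
\[
\sqrt\ell\log^2\ell\cdot\frac{2\ell^2\log^2\ell}{R^2}\leqslant0.01 .
\]
Let $B$ be the set of pasts of $\omega$ given which the event of Lemma~\ref{l:active} fails with probability more than $0.01$. Then $\PP(B)\leqslant C\ell^{2-d}$, and
\begin{equation}\label{e:eta}
\hat\bP(\eta=1\,|\,\text{past of }\omega)\geqslant0.98\qquad\text{outside }B .
\end{equation}

We next compare $\omega$ with $\omega_0$. If the cloud is good and $|X|\leqslant\ell$, each line of $\cV_0$ starts within distance $\ell+1+T(U+|v|)$ of the origin. By Lemma~\ref{l:geometry}(1),
\[
\bP^\cl(\omega\neq\omega_0)\leqslant\int_{\cV_0}(1-p_0)\,d\mu\leqslant C\,UT\,\frac{(\ell+UT)^2}{R^2}\leqslant0.01 .
\]
Given the cloud, $\omega^*$ has the law of $\omega$ and is independent of the past of $\omega$. By Lemma~\ref{l:median}, the event
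\[
E=\cA^c\cup\big\{|F(\omega^*)-m_0|\leqslant20\delta_0\big\}
\]
therefore has $\hat\bP$-probability at least $0.97$ given the cloud and the past of $\omega$.

On $E\cap\{\eta=1\}$, Lemma~\ref{l:transport} yields
\[
|G(\omega)-\bar m|\leqslant D:=|G(\omega)-F(\omega)|+C\Delta\one_\cA+\big|\Gamma^+(\bar V(t))-\bar m\big|+2\cdot\one_{\cA^c}.
\]
Since $G$ is a function of the past, \eqref{e:eta} gives
\[
0.95\ \EE\big[(G-\bar m)^2;B^c\big]\leqslant\hat\bE[D^2]\leqslant C(R/\ell)^d\,\bE[D^2].
\]
We bound $\bE[D^2]$ by \eqref{e:Delta} and Lemmas~\ref{l:good} and~\ref{l:velocity}, recalling that the law of $\bar V(t)$ is at most $C\gamma$. The result is
\[
\Var G\leqslant(R/\ell)^d\Big(e^{CUT}t^2\delta^2+e^{CU^{3/2}}R^dt^{1-d}\Big)+C\ell^{2-d}.
\]
We have $UT\leqslant C(\log\ell)^{d/(2d-4)}$, so the first term is at most $A\delta^2$. We also have $e^{CU^{3/2}}=\ell^{o(1)}$, so the second term is $\ell^{3d/2-b(d-1)+o(1)}$. This is at most $\ell^{2-d}$ because $b>b_d$. Finally, $\Var F\leqslant2\Var G+2\delta^2$, and we adjust the constants.\qed

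\section{Proof of Theorem~\ref{t:main}}\label{s:proof}

\subsection{Mixing}

Let $\ell$ be large, and let $t$ and $A$ be as in Proposition~\ref{p:main}. Set
\[
k=\lceil d(A+1)\log\ell\rceil,\qquad L=\ell\,k^{1/(d-2)},\qquad \tau=2L+2t .
\]
On centered $\cH([-L,L])$-measurable functions, define $\mathcal Kf=\Pi_L(f\circ\theta_\tau)$. Its adjoint is $\mathcal K^*f=\Pi_L(f\circ\theta_{-\tau})$. We write $\|\cdot\|$ for the norm of $L^2(\PP)$.

Let $|f|\leqslant1$, and apply Proposition~\ref{p:main} to $F=f\circ\theta_{L+t}$ and $G=(\mathcal Kf)\circ\theta_{-L-t}$. Since $\Pi_L$ is an orthogonal projection, $\|F-G\|^2=\|f\|^2-\|\mathcal Kf\|^2$. With $q=C\ell^{2-d}$, we get
\[
\|\mathcal Kf\|^2-q\leqslant\frac A{A+1}\big(\|f\|^2-q\big).
\]
The same holds for $\mathcal K^*$, using $G=f\circ\theta_{-L-t}$ and $F=(\mathcal K^*f)\circ\theta_{L+t}$. Both operators preserve the bound $|f|\leqslant1$, so we can iterate and obtain
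\begin{equation}\label{e:contraction}
\|\mathcal K^kf\|^2+\|(\mathcal K^*)^kf\|^2\leqslant C\ell^{2-d}.
\end{equation}

Now let $G$ be a function of the past and $F$ a function of the future, both centered and bounded by $1$. For $0\leqslant j\leqslant2k$, let
\[
a_j=\EE\big[(G\circ\theta_{-(2k-j)\tau})\ \mathcal K^j\Pi_LF\big].
\]
By Corollary~\ref{c:markov}, $a_0$ is within $CL^{2-d}$ of $\EE[G\cdot F\circ\theta_{2k\tau}]$. Shifting both factors of $a_j$ by $\tau$ and applying the corollary again gives $|a_j-a_{j+1}|\leqslant CL^{2-d}$. Finally, $a_{2k}=\EE[(\mathcal K^*)^k\Pi_LG\cdot\mathcal K^k\Pi_LF]$, which is bounded by \eqref{e:contraction}. We conclude that
\begin{equation}\label{e:alpha}
\alpha(2k\tau)\leqslant C\ell^{2-d}+CkL^{2-d}\leqslant C\ell^{2-d}.
\end{equation}

The time $2k\tau$ is at most $\exp(C(\log\ell)^{3/2})$ if $d=3$, and at most $\ell^C$ if $d\geqslant4$. As $\alpha$ is non-increasing, the first two rates follow. If $d\geqslant7$, then $k=\ell^{d/4+2b+o(1)}$. Since $b>5/2$, we also have
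\[
1+\frac{d/4+2b}{d-2}<b,
\]
so that $L\leqslant t$ and $2k\tau=\ell^{d/4+3b+o(1)}$. Taking $b$ close to $b_d$ in \eqref{e:alpha} gives every exponent below $(d-2)/(d/4+3b_d)=\kappa_d$.

To show that the whole flow is mixing, we must account for the atoms which never collide. It suffices to consider bounded functions $f$ and $f'$ of $V$ and of the atoms within some distance $r$ of the ball. Given $\cH(\RR)$, the atoms which never collide form a Poisson process, by Lemma~\ref{l:stopping}(2). The variables $f$ and $f'\circ\theta_s$ depend on its restrictions to $\{|x|\leqslant r\}$ and $\{|x+sv-Q(s)|\leqslant r\}$ respectively. The intersection of these sets has measure at most $Cr^{2d}s^{-d}$, so the conditional covariance tends to $0$ uniformly as $s\to\infty$.

The conditional expectations are $\EE[f|\cH(\RR)]$ and $\EE[f'|\cH(\RR)]\circ\theta_s$. We approximate $\EE[f|\cH(\RR)]$ and $\EE[f'|\cH(\RR)]$ in $L^2$ by $\Pi_nf$ and $\Pi_nf'$. Since $\alpha(s-2n)\to0$, the covariance of the conditional expectations tends to $0$ as well.

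\subsection{Law of large numbers}

The flow is ergodic and $\EE V=0$, so $Q(t)/t\to0$ almost surely by Birkhoff's theorem.

The lower bound on the variance is a Cram\'er--Rao type argument based on Galilean invariance. For $w\in\RR^d$ with $|w|\leqslant1$, let $\PP_w$ be obtained from $\PP$ by adding $w$ to all velocities. The law of $Q(t)$ under $\PP_w$ is that of $Q(t)+tw$ under $\PP$. The gas has intensity $e^{\psi}\mu$ under $\PP_w$, where $\psi(v)=w\cdot v-|w|^2/2$. By \eqref{e:law} and Lemma~\ref{l:stopping}(4), the relative entropy of $\PP$ with respect to $\PP_w$ on $\cH([0,t])$ equals
\[
\frac{M|w|^2}2+\EE\int_{S([0,t])\setminus S(\{0\})}\big(e^{\psi}-1-\psi\big)\,d\mu .
\]
By Lemma~\ref{l:geometry}(1), this is at most $C(1+t)|w|^2$.

Take $|w|=t^{-1/2}$, so that the entropy stays bounded. Suppose that $\EE|Q(t)|^2/t\to0$ along a sequence of times tending to infinity. The event $\{|Q(t)|\leqslant\sqrt t/2\}$ would then have probability tending to $1$ under $\PP$ and to $0$ under $\PP_w$. This forces the entropy to diverge, a contradiction.

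\subsection{Invariance principle}

We use the following theorem \cite{OY}. Let $(\beta_n)$ be a centered, strictly stationary real sequence, with strong mixing coefficients $\alpha_n$. Assume that $\EE|\beta_1|^{2+\epsilon}<\infty$ and $\sum_n\alpha_n^{\epsilon/(2+\epsilon)}<\infty$ for some $\epsilon>0$. Then $\Var(\beta_1+\dots+\beta_n)/n$ converges to a finite limit $\sigma^2$. If $\sigma>0$, the diffusively rescaled partial sums converge to $\sigma$ times a Brownian motion.

For $d\geqslant13$ we have $3d^2-41d+32>0$, that is, $\kappa_d>1$. Given a unit vector $e$, let $\beta_n=e\cdot(Q(n)-Q(n-1))$. These variables have moments of all orders, and $\alpha_n\leqslant\alpha(n-1)$. The theorem therefore applies with $\epsilon$ large. By rotation invariance $\sigma$ does not depend on $e$, and $\sigma>0$ by the previous subsection. Non-integer times cause no difficulty, since $n^{-1/2}\max_{j\leqslant n}\int_{j-1}^j|V(s)|\,ds\to0$ in $L^2$.

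The processes $(Q(nt)/\sqrt n)_{t\geqslant0}$ are thus tight. By the Cram\'er--Wold device, the increments of any limit point are centered Gaussian, with covariance $\sigma^2\,\mathrm{Id}$ per unit time. Increments over disjoint closed intervals are independent, because $\alpha(t)\to0$. Every limit point is continuous, and is therefore $\sigma$ times a standard Brownian motion.\qed

\section{Open problems}\label{s:open}

\paragraph{The optimal rate}

Corollary~\ref{c:markov} suggests that $\alpha(t)$ is at most of order $t^{2-d}$. This would give the invariance principle for every mass when $d\geqslant4$, and would leave $d=3$ as a borderline case. Our main losses are in Proposition~\ref{p:main}. We wait until the whole cloud has dispersed, and we pay a factor $(R/\ell)^d$ to place the ball near its center. Does the invariance principle hold for every mass when $3\leqslant d\leqslant12$?

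\paragraph{The plane}

For $d=2$, the sum in the proof of Lemma~\ref{l:geometry}(2) diverges logarithmically. We then have no bound on the number of atoms in $S^-\cap S^+$, and we do not know whether $\eta=1$ has positive probability. Is the planar Rayleigh gas mixing for every mass?

\begin{thebibliography}{99}

\bibitem{ABBT} J.~Allasia, R.~Baldasso, O.~Blondel and A.~Teixeira. Random Markov property for random walks in random environments. arXiv preprint, September 2024.

\bibitem{BV} S.~A.~Bethuelsen and F.~V\"ollering. Random walks on random walks: non-perturbative results in high dimensions. arXiv:2411.13926, 2024.

\bibitem{BGSR} T.~Bodineau, I.~Gallagher and L.~Saint-Raymond. The Brownian motion as the limit of a deterministic system of hard-spheres. \emph{Invent. Math.} 203 (2016).

\bibitem{BLB} T.~Bodineau and P.~Le~Bris. Linear Landau equation as a limit of a tagged particle in mean field interaction with a free gas. arXiv:2602.16440, 2026.

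\bibitem{BS95} C.~Boldrighini and M.~Soloveitchik. Drift and diffusion for a mechanical system. \emph{Probab. Theory Related Fields} 103 (1995).

\bibitem{CIP} C.~Cercignani, R.~Illner and M.~Pulvirenti. \emph{The Mathematical Theory of Dilute Gases}. Springer, 1994.

\bibitem{CFS} I.~P.~Cornfeld, S.~V.~Fomin and Ya.~G.~Sinai. \emph{Ergodic Theory}. Springer, 1982.

\bibitem{DGL} D.~D\"urr, S.~Goldstein and J.~L.~Lebowitz. A mechanical model of Brownian motion. \emph{Comm. Math. Phys.} 78 (1981).

\bibitem{ET90} L.~Erd\H os and D.~Q.~Tuyen. Ergodic properties of the multidimensional Rayleigh gas with a semipermeable barrier. \emph{J. Stat. Phys.} 59 (1990).

\bibitem{GLR} S.~Goldstein, J.~L.~Lebowitz and K.~Ravishankar. Ergodic properties of a system in contact with a heat bath: a one dimensional model. \emph{Comm. Math. Phys.} 85 (1982).

\bibitem{Harris} T.~E.~Harris. Diffusion with ``collisions'' between particles. \emph{J. Appl. Probab.} 2 (1965).

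\bibitem{Holley} R.~Holley. The motion of a heavy particle in an infinite one dimensional gas of hard spheres. \emph{Z. Wahrsch. Verw. Gebiete} 17 (1971).

\bibitem{IP} R.~Illner and M.~Pulvirenti. Global validity of the Boltzmann equation for a two-dimensional rare gas in vacuum. \emph{Comm. Math. Phys.} 105 (1986).

\bibitem{LP} G.~Last and M.~Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2018.

\bibitem{LT} C.~Lutsko and B.~T\'oth. Invariance principle for the random Lorentz gas -- beyond the Boltzmann--Grad limit. \emph{Comm. Math. Phys.} 379 (2020).

\bibitem{MS24} K.~Matthies and T.~Syntaka. Derivation of kinetic and diffusion equations from a hard-sphere Rayleigh gas using collision trees and semigroups. arXiv:2405.04449, 2024.

\bibitem{MT} S.~Meyn and R.~L.~Tweedie. \emph{Markov Chains and Stochastic Stability}. Second edition, Cambridge University Press, 2009.

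\bibitem{OY} H.~Oodaira and K.~Yoshihara. Functional central limit theorems for strictly stationary processes satisfying the strong mixing condition. \emph{K\=odai Math. Sem. Rep.} 24 (1972).

\bibitem{RR} G.~O.~Roberts and J.~S.~Rosenthal. Geometric ergodicity and hybrid Markov chains. \emph{Electron. Commun. Probab.} 2 (1997).

\bibitem{RW} M.~R\"ockner and F.-Y.~Wang. Weak Poincar\'e inequalities and $L^2$-convergence rates of Markov semigroups. \emph{J. Funct. Anal.} 185 (2001).

\bibitem{SS86} Ya.~G.~Sinai and M.~R.~Soloveichik. One-dimensional classical massive particle in the ideal gas. \emph{Comm. Math. Phys.} 104 (1986).

\bibitem{Spitzer} F.~Spitzer. Uniform motion with elastic collision of an infinite particle system. \emph{J. Math. Mech.} 18 (1969).

\bibitem{ST86} D.~Sz\'asz and B.~T\'oth. Bounds for the limiting variance of the ``heavy particle'' in $\RR^1$. \emph{Comm. Math. Phys.} 104 (1986).

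\bibitem{ST87} D.~Sz\'asz and B.~T\'oth. A dynamical theory of Brownian motion for the Rayleigh gas. \emph{J. Stat. Phys.} 47 (1987).

\end{thebibliography}

\end{document}
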